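\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Hyperbolicity of Splitting Graphs\\ with Arbitrary Non-Ascending Edge Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joining two splittings of a group whenever their intersection number is zero gives an analogue of the curve graph.
Handel and Mosher proved that this graph is hyperbolic for splittings over the trivial group.
I prove that it is hyperbolic for splittings over any elliptic family of subgroups, provided that no member of the family is conjugate to a proper subgroup of itself.
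The hyperbolicity constant is universal, and the group need only be finitely generated relative to elliptic subgroups.
In particular, the splittings of any finitely generated group over its finite subgroups form a hyperbolic graph.
An example shows that the proviso cannot be dropped.
\end{abstract}

\tableofcontents

\section{History}

\subsection{Intersection Numbers}

A simple closed curve on a surface determines a splitting of the fundamental group.
Scott~\cite{Scott} extended the intersection number of curves to splittings of finitely generated groups, and Scott and Swarup~\cite{SS} related intersection number zero to the existence of a common refinement.
The analogue of minimal position for curves is the ``very good position'' of Niblo, Sageev, Scott and Swarup~\cite{NSSS}, which is closely related to Guirardel's core~\cite{Guirardel}.
Lassonde~\cite{Lassonde} developed this theory without finite generation, by working in the Bass--Serre trees.

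\subsection{Hyperbolic Graphs}

Masur and Minsky~\cite{MM} proved that the curve graph of a surface is hyperbolic.
The constant was later shown to be independent of the surface~\cite{Aougab,Bowditch,CRS,HPW}.

Handel and Mosher proved hyperbolicity of the free splitting graph, first for free groups~\cite{HM} and then for groups relative to a free factor system~\cite{HMrel}.
Hilion and Horbez~\cite{HH} gave a proof for free groups using Hatcher's surgery on spheres~\cite{Hatcher}.
The constants in these proofs depend on the rank.
The free factor graph~\cite{BF,KR} and the cyclic splitting graphs of free groups and free products~\cite{Mann,Horbez} are also hyperbolic.
Up to quasi-isometry, they are obtained from free splitting graphs by adding edges.

\subsection{Deformation Spaces}

Free splitting graphs are attached to outer spaces.
For non-trivial edge groups, outer space is replaced by a deformation space of trees~\cite{Forester}.
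Guirardel and Levitt~\cite{GL} showed that these spaces behave most like outer space when they are non-ascending.
Baumslag--Solitar groups exhibit the phenomena that occur otherwise~\cite{Clay}.

\section{What Is Proved Here}

A {\bf splitting} of a group $G$ is a simplicial $G$-tree with one orbit of edges, no inversions and no global fixed point.
Equivariantly isomorphic splittings are identified.
Two splittings are {\bf compatible} if some $G$-tree collapses onto both.
A subgroup is {\bf elliptic} in a tree if it fixes a vertex.

Throughout, $\cA\subset\cH$ are families of subgroups of $G$.
We assume that $\cA$ is closed under conjugation and pairwise intersection, and that $G$ is generated by a finite set together with finitely many members of $\cH$.

\begin{defn}
The vertices of the {\bf splitting graph} $\cS=\cS(\cA,\cH)$ are the splittings whose edge stabilizers lie in $\cA$ and in which every member of $\cH$ is elliptic.
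Distinct compatible splittings are joined by an edge.
The family $\cA$ is {\bf non-ascending} if $gHg^{-1}\subset H$ implies $gHg^{-1}=H$, for all $H\in\cA$ and $g\in G$.
\end{defn}

\begin{thm}\label{MAIN}
Suppose that $\cA$ is non-ascending and $\cS$ is non-empty.
Then $\cS$ is connected and hyperbolic.
Every geodesic triangle with corners at vertices is $10^6$-slim.
\end{thm}

The members of $\cA$ need not be small or finitely generated, and no form of accessibility is assumed.

\begin{cor}
The following graphs, when non-empty, are connected and uniformly hyperbolic.
\begin{enumerate}
\item The graph of all splittings of a finitely generated group over finite subgroups.
\item The graph of splittings of a generalized Baumslag--Solitar group with no integral modulus other than $\pm1$, over and relative to its elliptic subgroups.
\item The graph of splittings of a compactly generated, unimodular, totally disconnected locally compact group over compact open subgroups.
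\item The graph $\cS(\cA,\cH)$, where $G$ is any group acting cocompactly on a tree, $\cH$ consists of the elliptic subgroups, and $\cA$ is non-ascending.
\end{enumerate}
\end{cor}

The proof also shows that the natural subsets of $\cS$ are quasiconvex.

\begin{thm}\label{CONVEX}
Under the hypotheses of Theorem~\ref{MAIN}, the following subsets of $\cS$ are $10^6$-quasiconvex.
\begin{enumerate}
\item The set $\cS(\cA',\cH')$, where $\cH'\supset\cH$, and $\cA'\subset\cA$ is closed under conjugation and pairwise intersection.
\item The set of vertices compatible with $T$, where $T$ is a splitting over an arbitrary subgroup in which every member of $\cH$ is elliptic.
\end{enumerate}
Given any collection of such subsets, add an edge between any two vertices that lie in a common member of the collection.
The resulting graph is hyperbolic, with a universal constant.
\end{thm}

The last statement gives analogues of the free factor graph and of the cyclic splitting graph.

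Some hypothesis on $\cA$ is needed, since a splitting graph of $BS(1,30)$ contains a flat plane (Section~\ref{NECESSARY}).
I do not determine which ascending families give hyperbolic graphs, nor when $\cS$ has infinite diameter.

\section{Preliminaries and Main Ideas}\label{PRELIM}

\subsection{Outline}

Think of splittings as spheres in a $3$-manifold.
A pair of crossing edges is then a circle of intersection.
Because edge stabilizers are elliptic, we can pick a root on each sphere, and each circle bounds a disc on each sphere away from the root.
When the union of the two discs is embedded, it is a new splitting.
We call it a unicorn, after the unicorn arcs of~\cite{HPW}.
For free groups, surgery was described in terms of the core by Clay, Qing and Rafi~\cite{CQR}.

As in~\cite{HM,HH}, the aim is to show that surgery paths toward a common target merge (Proposition~\ref{MERGE}).
Those proofs use a bound on complexity in terms of the rank, and we have no such bound.
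Instead, we find discs in two spheres that meet in at most one arc, and show that this property can be recovered when one sphere is replaced by a disjoint one.
The non-ascending hypothesis is used only once, in Lemma~\ref{CONSTANT}.

\subsection{Trees}

Every splitting is a minimal tree, so it has no vertex of valence one.
Suppose some $T\in\cS$ is a line.
Its edge stabilizer $H$ is then normal, with $G/H\cong\Z$ or $D_\infty$.
Being normal and elliptic, $H$ acts trivially on every member of $\cS$.
Each of $\Z$ and $D_\infty$ has only one splitting, so $\cS=\{T\}$.
\emph{From now on we assume that no member of $\cS$ is a line.}

An edge $e$ divides the vertices of its tree into two {\bf sides} $X$ and $X^*$, also called {\bf half-trees}.
Two subsets of a set are {\bf nested} if one of them or its complement is disjoint from the other or its complement.
We use the standard construction of trees from nested sets~\cite{Dunwoody}, in the following form.

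\begin{lem}\label{WALLS}
Let $G$ act on a set $K$.
Let $\mathcal U$ be an invariant family of pairwise nested, non-empty, proper subsets, closed under complementation.
Suppose that any two points are separated by only finitely many members, and that no member is a translate of its complement.
Then there is an equivariant map from $K$ to the vertices of a $G$-tree without inversions, such that taking preimages is a bijection from the half-trees to $\mathcal U$.
\end{lem}

Passing to an invariant subfamily corresponds to collapsing edges.

\subsection{Small Corners}

Call $S\subset G$ {\bf small} if $Sv$ is bounded for every vertex $v$ of every tree in $\cS$.
A finite union of cosets $Hg$, with $H\in\cA$, is small.

For a side $X$ of an edge $e$ and a vertex $x$ of the same tree, let $X_x=\{g\in G\mid gx\in X\}$.
This is the usual almost invariant set, and it is not small.
Changing $x$ changes $X_x$ by finitely many cosets $G_eg$.
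We say that the {\bf corner} $(X,Y)$ of two half-trees is small if $X_x\cap Y_y$ is small; this does not depend on $x$ and $y$.
Write $X\leq Y$ if $(X,Y^*)$ is small, and $X\approx Y$ if $X\leq Y\leq X$.
Two edges {\bf cross} if none of their four corners is small.

\begin{lem}\label{PARALLEL}
If half-trees $X$ of $A\in\cS$ and $Y$ of $B\in\cS$ satisfy $X\approx Y$, then $A=B$.
\end{lem}

\begin{proof}
Since $A$ is not a line, no two vertices of valence two are adjacent, and the stabilizer of such a vertex exchanges its two edges.
It follows that two half-trees of $A$ form a small corner exactly when their intersection is empty or is a single vertex of valence two.
So the $\approx$-classes of half-trees of $A$, ordered by $\leq$, are the half-trees of the tree $A'$ obtained by suppressing the vertices of valence two.

These classes are the translates of the classes of $X$ and $X^*$.
Hence $X\approx Y$ gives an equivariant isomorphism $A'\cong B'$.
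We recover $A$ from $A'$ by subdividing the inverted edges, and likewise for $B$.
\end{proof}

\begin{lem}\label{FINITE}
Fix vertices $x$ of $A\in\cS$ and $y$ of $B\in\cS$.
There are only finitely many orbits of pairs $(X,Y)$ of half-trees of $A$ and $B$ for which $X_x$ and $Y_y$ are not nested.
\end{lem}

\begin{proof}
Let $G$ be generated by a finite set $F$ and by $H_1,\ldots,H_r\in\cH$.
Let $\Gamma$ be the connected graph on $G\sqcup\coprod G/H_i$ in which $g$ is joined to $gs$, for $s\in F$, and to each $gH_i$.
The orbit maps of $x$ and $y$ extend equivariantly to the vertices of $\Gamma$.
Let $\hat X$ be the preimage of a side $X$ of $e$, and let $\partial\hat X$ be the set of endpoints of edges leaving $\hat X$.

As $\Gamma$ has finitely many orbits of edges, $\partial\hat X$ is a finite union of $G_e$-orbits.
Since $G_e$ fixes a vertex of $B$, only finitely many $G_e$-orbits of edges of $B$ separate the image of $\partial\hat X$.
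The same holds with $A$ and $B$ exchanged.
So, outside finitely many orbits of pairs, we may pass to complements to get $\partial\hat X\subset\hat Y$ and $\partial\hat Y\subset\hat X$.
Then no edge of $\Gamma$ leaves $\hat X^*\cap\hat Y^*$, so this set is empty.
\end{proof}

\section{Very Good Position}

The construction in this section is a version of those in~\cite{NSSS,Guirardel,Lassonde}.
We include a proof because we need fixed points for elliptic subgroups.

Let $T_1,\ldots,T_n$ be distinct members of $\cS$.
A tuple of vertices $x_i\in T_i$ is {\bf consistent} if no corner $(X,Y)$ with $x_i\in X$, $x_j\in Y$ and $i\neq j$ is small.

\begin{lem}\label{EXTEND}
Let $H$ be elliptic in $T_n$.
Every consistent tuple $(x_1,\ldots,x_{n-1})$ fixed by $H$ extends to a consistent tuple $(x_1,\ldots,x_n)$ fixed by $H$.
\end{lem}

\begin{proof}
Call a half-tree $Y$ of $T_n$ \emph{forced} if $X\leq Y$ for some half-tree $X$ containing some $x_i$.
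The possible choices of $x_n$ form the intersection of the forced half-trees.
If this intersection is non-empty, it is an $H$-invariant subtree, and so contains a vertex fixed by $H$.

Any two forced half-trees meet.
Otherwise $X\leq Y\leq Y'^*\leq X'^*$, so $(X,X')$ is small.
By consistency, $X$ and $X'$ lie in the same tree $T_i$.
Both contain $x_i$, so they meet in a single vertex of valence two, and $X'^*\subset X$.
Then $X\approx Y$, contrary to Lemma~\ref{PARALLEL}.

Fix a vertex $y$ of $T_n$, and suppose $x_i\in X\leq Y$ and $y\notin Y$.
The set $X_{x_i}\cap Y^*_y$ contains $1$.
The other three corners are not small, using Lemma~\ref{PARALLEL} again.
By Lemma~\ref{FINITE}, the pair $(X,Y)$ lies in one of finitely many orbits.
For each orbit, $(X_{x_i}\cap Y^*_y)y$ lies within bounded distance of the edge of $Y$.
So this edge is at uniformly bounded distance from $y$.

The forced half-trees omitting $y$ therefore form a finite chain.
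If the chain is empty, then $y$ lies in every forced half-tree.
Otherwise, the vertex of its smallest member closest to $y$ does.
\end{proof}

The {\bf core} $K$ of $T_1,\ldots,T_n$ is the $G$-set of consistent tuples.
We regard half-trees also as subsets of $K$.
The core has the following properties.

\begin{description}
\item[(K1)] The projection to the core of any subcollection is onto.
For $H\in\cH$, there are $H$-fixed points, and they lift to $H$-fixed points.
\item[(K2)] Half-trees of different trees are disjoint in $K$ exactly when their corner is small.
So two edges either cross or have nested sides, and distinct edges have distinct sides.
\item[(K3)] If $e$ crosses $f$, then every pair consisting of an endpoint of $e$ and an endpoint of $f$ occurs in a point of $K$.
\end{description}

Here (K1) is Lemma~\ref{EXTEND}.
For (K2), a corner that is not small meets every orbit in $K$, and the last assertion follows from (K1) and Lemma~\ref{PARALLEL}.
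For (K3), a half-tree containing an endpoint of $e$ contains a side of $e$, so the pair is consistent.

In particular, a corner $(X,Y)$ of different trees is small exactly when $X_x\cap Y_y$ is empty for some $x$ and $y$.
So crossing and the core depend only on the trees involved, and not on $\cA$ and $\cH$.
Moreover, two members of $\cS$ are compatible exactly when no edge of one crosses an edge of the other.
For one direction take base points coming from a common refinement, and for the other apply Lemma~\ref{WALLS} to $K$.

\section{Surgery}\label{SURGERY}

Fix finitely many members of $\cS$, one of which is called $B$, and let $K$ be their core.
For each edge $e$ of each tree choose a {\bf root} $o(e)\in K$, so that $o(ge)=g\,o(e)$.
This is possible by (K1), which also lets us lift the roots when more trees are added.
If $e$ crosses $f$, let $e^f$ be the side of $e$ not containing $o(f)$.
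We write $d$ for distance in $\cS$.

\subsection{Squares}

A {\bf square} is a pair $\alpha=(e,f)$ of crossing edges with $f$ in $B$.
It is an {\bf $A$-square} if $e$ lies in $A$.
Its stabilizer is $G_\alpha=G_e\cap G_f\in\cA$, its {\bf cap} is $e^f$, and its {\bf quadrant} is
\[
Q(\alpha)=e^f\cap f^e .
\]

\begin{defn}
The square $(e,f')$ is {\bf beyond} $(e,f)$ if $f'^{\,e}\subsetneq f^e$.
The square $(e',f)$ is {\bf inside} $(e,f)$ if $e'^{\,f}\subsetneq e^f$, and {\bf crosses} $(e,f)$ if $e'$ crosses $e$.
The edges $e$ and $e'$ may belong to different trees.
\end{defn}

The caps of two squares on the same edge $f$ both omit $o(f)$.
So either the squares cross, or the caps are disjoint, or one cap contains the other.

Translates of $(e,f)$ with the same first edge have their $B$-edges at equal distances from the $B$-coordinate of $o(e)$.
The corresponding translates of $f^e$ are thus equal or disjoint.
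In the same way, distinct translates with the same $B$-edge have disjoint caps.
Hence a square is beyond at most one translate of $\alpha$, and inside at most one.
In particular,
\begin{equation}\label{STAB}
G_{\alpha'}\subset G_\alpha\quad\text{whenever $\alpha'$ is beyond or inside $\alpha$.}
\end{equation}
Each of the two relations induces a strict partial order on the set of orbits of squares, which is finite by Lemma~\ref{FINITE}.

\begin{defn}
A square $\alpha$ {\bf avoids} $\beta$ if no square beyond $\alpha$ is inside a translate of $\beta$.
A {\bf unicorn} is a square that avoids itself.
Let $D(\beta)$ consist of the translates of $\beta$ and all squares inside them.
A {\bf leaf} of $D(\beta)$ is a member with no member of $D(\beta)$ beyond it.
\end{defn}

Every member of $D(\beta)$ is a leaf or has a leaf beyond it.
The leaves of $D(\beta)$ are unicorns, and they avoid each other.
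A unicorn $\beta$ is itself a leaf of $D(\beta)$.
For $A$-squares, exchanging the roles of $A$ and $B$ exchanges ``beyond'' and ``inside,'' and preserves unicorns and quadrants.

\subsection{Pieces}

Suppose that $e$ crosses some edge of $B$.
An edge of $B$ between two edges crossing $e$ also crosses $e$.
So the edges crossing $e$ form a subtree $N(e)\subset B$.
If $f$ is not in $N(e)$, then by (K2) the side of $f$ away from $N(e)$ lies in one side of $e$.

A {\bf piece} is a pair $(e,R)$, where $R$ is a component of the forest obtained from $B$ by deleting some open edges of $N(e)$.
Its {\bf support} is $R\cap N(e)$.
A square $(e,f)$ is a {\bf boundary} square if exactly one endpoint of $f$ lies in $R$, and an {\bf interior} square if both do.

Define $r\colon K\to K$ as follows.
If the $B$-coordinate of $k$ lies in $R$, then $r(k)=k$.
Otherwise $r(k)=o(f)$, where $f$ is the boundary edge separating that coordinate from $R$.
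The {\bf sides of the piece} are the preimages under $r$ of the sides of $e$.

Two cases will be used.
For $\alpha=(e,f)$, the quadrant $Q(\alpha)$ is a side of the piece $(e,f^e)$, and we call $f^e\cap N(e)$ the support of $\alpha$.
If $\alpha'=(e,f')$ is beyond $\alpha$, the symmetric difference $Q(\alpha)\triangle Q(\alpha')$ is a side of the piece $(e,f^e\setminus f'^{\,e})$.

\begin{lem}\label{NEST}
Two pieces $(e,R)$ and $(e',R')$ have nested sides in each of the following cases.
\begin{enumerate}
\item[(a)] Their supports are disjoint.
\item[(b)] The edges $e$ and $e'$ are distinct and do not cross, and no interior square of either piece is inside a boundary square of the other.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A half-tree of $B$ disjoint from the support of a piece lies in one side of the piece.
Indeed, either it is separated from $R$ by a single boundary edge, or it lies in $R$ and is disjoint from $N(e)$.
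Apply this to the two sides of an edge separating the supports.

(b) We may assume that the supports share a vertex $y$.
Choose disjoint sides $X$ and $X'$ of $e$ and $e'$.
We claim that $r^{-1}(X)$ and $r'^{-1}(X')$ are disjoint.

Suppose that $k$ lies in both, and follow the geodesic from $y$ to the $B$-coordinate of $k$.
It meets a boundary edge, since otherwise $k\in X\cap X'$.
Let $f$ be the first one, say a boundary edge of $R$.
Then $o(f)\in X$, so $f$ is not a boundary edge of $R'$, and $f$ lies in $R'$.

If $e'$ crosses $f$, then $e'^{\,f}=X'\subsetneq X^*=e^f$, contrary to the hypothesis.
Otherwise, the side $Z$ of $f$ away from $y$ is disjoint from $N(e')$.
So $Z$ lies in $R'$ and in one side of $e'$.
Since $Z$ meets $X$, that side is $X'^*$.
Then $r'(k)=k\notin X'$, a contradiction.
\end{proof}

Two quadrants with the same first edge are clearly nested.
So the translates of the quadrant of a unicorn are pairwise nested.

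\begin{lem}\label{SPLIT}
Let $U=Q(\alpha)$, or let $U=Q(\alpha)\triangle Q(\alpha')$, where $\alpha'$ is beyond $\alpha$ and $G_{\alpha'}=G_\alpha$.
Suppose that the translates of $U$ are pairwise nested.
In the second case, suppose also that $\{g\mid gk\in U\}$ is not small, for $k\in K$.
Then $U$ is the preimage of a half-tree of a splitting $[U]\in\cS$ with edge stabilizer $G_\alpha$.
\end{lem}

\begin{proof}
Write $\alpha=(e,f)$, with $e$ in $A$.
If $gQ(\alpha)$ contains $k$ but not $k'$, then $ge$ or $gf$ is one of the finitely many edges separating $k$ from $k'$.
At most one translate of $\alpha$ involving a given edge has $k$ in its quadrant.
The same holds for $\alpha'$.
So only finitely many translates of $U$ separate $k$ from $k'$.

The set $U$ is pulled back from the core of $A$ and $B$.
Consider pairs of points of that core which differ by moving one coordinate across one edge.
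By (K3), the edges for which $U$ separates such a pair are exactly $e$ and the boundary edges of the piece.
An element preserving $\{U,U^*\}$ therefore fixes $e$.
It also fixes $f$, the boundary edge closest to $o(e)$.
So it lies in $G_\alpha$ and preserves $U$.

Lemma~\ref{WALLS} now gives a tree with one orbit of edges and edge stabilizer $G_\alpha$.
The members of $\cH$ are elliptic in it by (K1).
If $G$ fixed a vertex, then $\{g\mid gk\in U\}$ or its complement would lie in one coset of $G_\alpha$.
But neither set is small.
\end{proof}

For a unicorn $\alpha$ we write $[\alpha]=[Q(\alpha)]$, and we omit the brackets inside $d(\cdot,\cdot)$.

\subsection{Unicorn Paths}

\begin{lem}\label{MOVES}
Let $\alpha$ be an $A$-unicorn.
\begin{enumerate}
\item[(a)] If $\beta$ is a $C$-unicorn, where $C$ is equal to or compatible with $A$, and if $\alpha$ and $\beta$ avoid each other, then $d(\alpha,\beta)\leq1$.
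\item[(b)] If there is no square beyond $\alpha$, then $d(\alpha,B)\leq1$.
\item[(c)] If there is a square beyond $\alpha$, then there is a unicorn $\alpha'$ beyond $\alpha$ with $d(\alpha,\alpha')\leq1$.
If the given square lies in $D(\beta)$, we may take $\alpha'\in D(\beta)$.
\item[(d)] Suppose that $d(A,C)=1$ and $d(C,B)\geq2$.
If $D(\alpha)$ contains no $C$-square, then $d(\alpha,C)\leq1$.
\item[(e)] If $C$ is compatible with both $A$ and $B$, then $d(\alpha,C)\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{WALLS}, it suffices to check that the relevant sets are nested.
Parts (a) and (d) follow from Lemma~\ref{NEST}(b), using the pieces $(c,B)$ for edges $c$ of $C$ in part (d).
In (b), the support of $\alpha$ is a single vertex, so each edge of $B$ has a side contained in $Q(\alpha)$ or its complement.

For (c), consider the squares beyond $\alpha$, or those of them in $D(\beta)$.
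Choose one whose orbit is minimal for the relation ``inside,'' and call it $\alpha'$.
Then $\alpha$ avoids $\alpha'$, and $\alpha'$ avoids both $\alpha'$ and $\alpha$.
Apply (a).

For (e), let $\alpha=(e,f)$ and let $c$ be an edge of $C$.
Some side of $c$ lies in a side of $e$, and some side of $c$ lies in a side of $f$.
These are the same side of $c$, because $e$ crosses $f$.
That side is contained in $Q(\alpha)$ or its complement.
\end{proof}

\begin{defn}
Let $\cL(A,B)$ consist of $A$, $B$ and all splittings $[\alpha]$, where $\alpha$ is a unicorn for the pair $A,B$ and some choice of roots.
Note that $\cL(A,B)=\cL(B,A)$.
\end{defn}

\begin{prop}\label{PATHS}
The set $\cL(A,B)$ spans a connected subgraph, so $\cS$ is connected.
Every member of $\cL(A,B)$ lies within $2d(A,B)$ of $A$.
\end{prop}

\begin{proof}
We may assume that $A$ and $B$ are not compatible, so that there is a unicorn.
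Parts (b) and (c) of Lemma~\ref{MOVES} join each unicorn to $B$ within $\cL(A,B)$, and by symmetry also to $A$.

Let $A=A_0,\ldots,A_n=B$ be a geodesic, and work in the core of these trees.
Let $\alpha_0$ be an $A$-unicorn.
Suppose that we have an $A_i$-unicorn $\alpha_i$ with $i<n-2$.
By (d) and (a), either $d(\alpha_i,A_{i+1})\leq1$, or $D(\alpha_i)$ has a leaf $\alpha_{i+1}$ which is an $A_{i+1}$-square with $d(\alpha_i,\alpha_{i+1})\leq1$.
If we reach $i=n-2$, the first alternative holds by (e).
So $d(A,\alpha_0)\leq 2i+2$ for some $i\leq n-2$.
\end{proof}

\section{Unicorn Paths Merge}

From now on $\cA$ is non-ascending.
This section proves the following.

\begin{prop}\label{MERGE}
If $W\in\cL(A,B)$ and $d(W,A)>10\,d(A,C)$, then $W$ lies within distance $4$ of $\cL(C,B)$.
\end{prop}

We may assume that $L=d(A,C)\geq1$ and that $W=[w]$ for a unicorn $w$.
Choose a geodesic $A=A_0,\ldots,A_L=C$.
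Proposition~\ref{PATHS} gives $d(A,B)>5L$, so $d(A_i,B)>4$ for every $i$.
We work in the core of $A_0,\ldots,A_L,B$, lifting the roots that define $w$.
For a unicorn $\alpha$, put $|\alpha|=d(A,\alpha)$.

\subsection{Making the Stabilizers Constant}

\begin{lem}\label{CONSTANT}
There is an invariant set $\cM$ of squares with the following properties.
\begin{enumerate}
\item If $\alpha\in\cM$ and $\alpha'$ is beyond or inside $\alpha$, then $\alpha'\in\cM$ and $G_{\alpha'}=G_\alpha$.
\item $\cM$ contains an $A$-unicorn $u$ with $d(u,w)\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cM$ be a minimal non-empty invariant set closed under passing to squares beyond or inside its members.
Take $\alpha$ and $\alpha'$ as in (1).
By minimality, a finite sequence of such steps leads from $\alpha'$ to a translate $g\alpha$.
By~\eqref{STAB},
\[
gG_\alpha g^{-1}\subset G_{\alpha'}\subset G_\alpha .
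\]
These groups are equal because $\cA$ is non-ascending.

Let $i$ be least such that $\cM$ contains an $A_i$-square, and take such a square with nothing beyond it.
If $i>0$, parts (b) and (d) of Lemma~\ref{MOVES} give $d(A_{i-1},B)\leq2$, which is false.
So $\cM$ contains an $A$-unicorn.

If an $A$-square of $\cM$ lies in $D(w)$, let $u$ be a leaf of $D(w)$ equal to or beyond it.
If a square of $\cM$ is beyond $w$, do the same with $A$ and $B$ exchanged.
Otherwise, let $u$ be any $A$-unicorn in $\cM$.
In every case $u$ and $w$ avoid each other.
\end{proof}

Fix $\cM$ and $u$.
Then $|u|\geq10L$ and $D(u)\subset\cM$.
If $\delta$ and $g\delta$ are both beyond $\alpha\in\cM$, then $g\alpha=\alpha$, and so $g\delta=\delta$.
The same applies to ``inside.''
We record this.

\begin{description}
\item[(U)] A square has at most one translate beyond a given member of $\cM$, and at most one translate inside it.
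\end{description}

\subsection{Spiraling Makes No Progress}

Let $\gamma_0\in D(u)$ be a unicorn, and let $I$ be the set of members of $D(u)$ beyond $\gamma_0$.
Say that $\gamma\in I$ {\bf spirals} if $\gamma$ is beyond every member of $I$ that is inside a translate of $\gamma$.
This is the pattern produced by a Dehn twist.

\begin{lem}\label{SPIRAL}
If $\gamma\in I$ and every member of $I\cap D(\gamma)$ spirals, then $\gamma$ is a unicorn and $d(\gamma_0,\gamma)\leq2$.
\end{lem}

\begin{proof}
Since $\gamma$ spirals, we can list $I\cap D(\gamma)$ as $\gamma_1,\ldots,\gamma_k=\gamma$, with each $\gamma_{i+1}$ beyond $\gamma_i$.
Write $\gamma_i=(c,f_i)$.
For $0\leq l\leq k$ we have:

\begin{description}
\item[($*$)] A square that is beyond $\gamma_0$ and inside a translate of $\gamma_l$ equals $\gamma_m$ for some $m<l$.
\end{description}

For $l=0$ there is no such square, as $\gamma_0$ is a unicorn.
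For $l>0$ this holds because $\gamma_l$ spirals.
Hence $\gamma_i$ avoids $\gamma_l$ whenever $l\leq i+1$, and every $\gamma_i$ is a unicorn.

If all the $[\gamma_i]$ are equal, we are done.
Otherwise take the least $i$ with $[\gamma_i]\neq[\gamma_{i+1}]$, and let $U=Q(\gamma_i)\triangle Q(\gamma_{i+1})$.
By Lemma~\ref{PARALLEL}, $U$ satisfies the non-smallness hypothesis of Lemma~\ref{SPLIT}.
We claim that $U$ is nested with $gU$, $gQ(\gamma_i)$ and $gQ(\gamma_k)$, for all $g\in G$.

The interior squares of the piece defining $U$ are beyond $\gamma_0$, and none of them is a $\gamma_m$.
So if $gc\neq c$, the claim follows from ($*$) and Lemma~\ref{NEST}(b).
Suppose that $gc=c$.
If $g\gamma_0\neq\gamma_0$, the sets in question lie in the disjoint half-trees $f_0^{\,c}$ and $gf_0^{\,c}$.
If $g\gamma_0=\gamma_0$, then $g$ fixes every $\gamma_l$.
Now $U$ is nested with $Q(\gamma_k)$ by Lemma~\ref{NEST}(a).
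It is nested with $Q(\gamma_i)$ because $Q(\gamma_{i+1})$ is contained in or disjoint from $Q(\gamma_i)$.

Thus $[U]$ is a vertex of $\cS$ within distance $1$ of both $[\gamma_i]=[\gamma_0]$ and $[\gamma]$.
\end{proof}

\subsection{Tame Pairs}

Two squares {\bf clash} if their first edges cross and their supports share a vertex.
By Lemma~\ref{NEST}, unicorns from different trees that avoid each other and do not clash have nested quadrants.
If squares equal to or beyond $\alpha$ and $\beta$ clash, then so do $\alpha$ and $\beta$.

\begin{defn}
A {\bf tame pair at stage $j$} consists of an $A$-unicorn $\alpha$ and an $A_j$-unicorn $\beta$ in $D(u)$, avoiding each other, such that one of the following holds.
\begin{enumerate}
\item No translates of $\alpha$ and $\beta$ clash.
\item $\alpha$ and $\beta$ clash, they have the same $B$-edge and the same stabilizer, and every clashing pair of their translates is a translate of $(\alpha,\beta)$.
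\end{enumerate}
\end{defn}

In the second case, $\beta$ is the only translate of $\beta$ that clashes with $\alpha$, and vice versa.
Also, writing $\alpha=(e,f)$ and $\beta=(c,f)$, we have $f^e=f^c$, since the supports meet.

\begin{lem}\label{CLOSE}
Let $(\alpha,\beta)$ be a tame pair.
\begin{enumerate}
\item[(a)] If unicorns $\alpha'$ and $\beta'$, equal to or beyond $\alpha$ and $\beta$, avoid each other, then $d(\alpha',\beta')\leq2$.
\item[(b)] If $\beta'$ is a leaf of $D(u)$ equal to or beyond $\beta$, then $d(\beta',u)\leq3$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $g\beta'$ clashes with $\alpha'$, then $g\beta$ clashes with $\alpha$, so $g\in G_\beta=G_{\beta'}$.
Thus all other translates of $Q(\beta')$ are nested with $Q(\alpha')$.
So the splittings $[\alpha']$ and $[\beta']$ have at most one orbit of crossing pairs of edges.
If there is one, it gives a square for these two splittings with nothing beyond or inside it.
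By Lemma~\ref{MOVES}(b) and symmetry, this unicorn is within distance $1$ of both.

(b) Let $\alpha'$ be a leaf of $D(u)$ equal to or beyond $\alpha$.
Then $d(\alpha',u)\leq1$, and (a) applies to $\alpha'$ and $\beta'$.
\end{proof}

Say that a square {\bf meets} $\sigma$ if it is inside $\sigma$ or crosses $\sigma$.
Equivalently, it has the same $B$-edge as $\sigma$, and its cap intersects the cap of $\sigma$ without containing it.
In particular, a square that meets a square inside $\sigma$ also meets $\sigma$.
Say that $a$ {\bf misses} $\sigma$ if no square beyond $a$ meets a translate of $\sigma$.

\begin{lem}\label{WHOLE}
Let $a$ be an $A$-unicorn and $b$ an $A_i$-unicorn, each missing the other.
If $a$ and $b$ clash and have different $B$-edges, then $|a|\leq2i+1$.
\end{lem}

\begin{proof}
Write $a=(e,f)$ and $b=(c,f')$, and let $y$ lie in both supports.
Suppose that $c$ crosses $f$.
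Then the geodesic that starts at $y$ and ends with the edge $f$ lies in $N(e)\cap N(c)$.
If it contains $f'$, then $(e,f')$ is beyond $a$ and crosses $b$.
If not, then $(c,f)$ is beyond $b$ and crosses $a$.
Both are excluded, so $c$ does not cross $f$.

The complement of $f^e$ is therefore disjoint from $N(c)$, and lies in one side of $c$.
It contains $o(e)$, so $c^e\subset f^e$.
Symmetrically, $e^c\subset f'^{\,c}$.

Now let $A$ play the role of $B$, so that $\bar a=(f,e)$ is a unicorn and $(c,e)$ is inside it.
Let $v=(c,e_1)$ be a leaf of $D(\bar a)$ equal to or beyond $(c,e)$.
Then $v$ and $\bar a$ are unicorns that avoid each other, and $e_1^{\,c}\subset f'^{\,c}$.

Suppose that a translate $(f_2,e_2)$ of $\bar a$ clashes with $v$.
Then $f_2$ crosses $c$, and some vertex $x$ of $A$ lies in both supports.
By (K3), $x$ occurs in $K$ together with each endpoint of $f_2$, and also together with each endpoint of $c$.
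Since $x\in e_1^{\,c}\subset f'^{\,c}$, both endpoints of $f_2$ lie in $f'^{\,c}$.
Since $x\in e_2^{\,f_2}$, this half-tree intersects both sides of $c$.
With $B$ in its original role, this says that $(c,f_2)$ is beyond $b$ and meets the translate $(e_2,f_2)$ of $a$.
But $b$ misses $a$.

So there is no such clash, and $d(a,v)\leq1$.
Finally $[v]\in\cL(A,A_i)$, so $|v|\leq2i$ by Proposition~\ref{PATHS}.
\end{proof}

\subsection{The Inductive Step}

\begin{lem}\label{STEP}
Let $1\leq j<L$, and let $(\alpha,\beta)$ be a tame pair at stage $j$ with $|\beta|\leq10j-6$.
Then there is a tame pair $(a,b)$ at stage $j+1$ with $|b|\leq10j+4$.
\end{lem}

\begin{proof}
\emph{Step 1: Find a square that does not spiral.}
By Lemma~\ref{CLOSE}(b), every leaf of $D(u)$ equal to or beyond $\beta$ has distance at least $10L-3\geq10j+7$ from $A$.
Applying Lemma~\ref{MOVES}(c) repeatedly, we find a unicorn $\gamma_0\in D(u)$ beyond $\beta$ with $|\gamma_0|=10j+1$.
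Define $I$ and spiraling using $\gamma_0$.
There is a leaf of $D(u)$ beyond $\gamma_0$, and it is not within distance $2$ of $\gamma_0$.
By Lemma~\ref{SPIRAL}, some member of $I$ does not spiral.

Choose such a member $\gamma^*$ whose orbit is minimal for the relation ``inside.''
There is $\gamma'\in I$, inside a translate of $\gamma^*$, such that $\gamma^*$ is not beyond $\gamma'$.
By (U), these properties persist when we pass to a member of $D(\gamma^*)$ beyond $\gamma'$.
So we may take $\gamma'$ to be a leaf of $D(\gamma^*)$.
By minimality, every member of $I\cap D(\gamma')$ spirals.
Lemma~\ref{SPIRAL} gives
\begin{equation}\label{PLACE}
10j-1\leq|\gamma'|\leq10j+3 .
\end{equation}

\emph{Step 2: For some $\sigma\in\{\gamma',\gamma^*\}$, there is a leaf $a$ of $D(\sigma)$, equal to or beyond $\alpha$, that misses $\sigma$.}
By an \emph{$\alpha$-square} we mean a translate of $\alpha$ or of a square beyond $\alpha$.

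Suppose first that no $\alpha$-square crosses $\gamma'$, and put $\sigma=\gamma'$.
Note that $\gamma'$ avoids $\alpha$, because $\beta$ does.
If $\alpha$ avoided $\gamma'$, then Lemma~\ref{CLOSE}(a) would give $|\gamma'|\leq|\alpha|+2\leq|\beta|+4$, contrary to~\eqref{PLACE}.
So $D(\gamma')$ has a leaf $a$ beyond $\alpha$, and this leaf misses $\gamma'$.

Now suppose that an $\alpha$-square $a_0$ crosses $\gamma'$, and put $\sigma=\gamma^*$.
The corresponding translate of $\alpha$ clashes with $\beta$, so it is $\alpha$.
Thus $a_0$ is equal to or beyond $\alpha$.
Similarly, if a square equal to or beyond $\alpha$ crosses $g\gamma^*$, then $g\beta=\beta$, and so $g\gamma^*=\gamma^*$.

The square $\gamma'$ is inside some $g\gamma^*$.
This translate is not $\gamma^*$, because $\gamma'$ and $\gamma^*$ have the same first edge.
So $a_0$ meets $g\gamma^*$ without crossing it, and $a_0\in D(\gamma^*)$.
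Let $a$ be a leaf of $D(\gamma^*)$ equal to or beyond $a_0$.
If $a$ does not miss $\gamma^*$, then a square beyond $a_0$ crosses $\gamma^*$ itself.
In that case the common $B$-edge of $a_0$ and $\gamma'$ separates the $B$-edge of $\gamma^*$ from the common $B$-edge of $\alpha$ and $\beta$.
Then $\gamma^*$ is beyond $\gamma'$, which is false.

\emph{Step 3: Construct $b$.}
By~\eqref{PLACE}, $|\gamma'|>j+2$.
So $D(\gamma')$ contains an $A_{j+1}$-square, by Lemma~\ref{MOVES}(d).
Hence $D(\sigma)$ has a leaf $b$ which is an $A_{j+1}$-square.
The squares $a$, $b$ and $\gamma'$ are all leaves of $D(\sigma)\subset D(u)$, so they are unicorns that avoid each other.
Lemmas~\ref{MOVES}(a) and~\ref{CLOSE}(a) give $d(b,\gamma')\leq1$ and $d(a,\gamma')\leq2$.
Therefore
\[
|b|\leq10j+4\qquad\text{and}\qquad|a|\geq10j-3>2(j+1)+1 .
\]

\emph{Step 4: The pair is tame.}
Since $A_j$ and $A_{j+1}$ are compatible, the leaf $b$ misses $\sigma$.
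So $a$ and $b$ both miss $\sigma$, and both are inside translates of $\sigma$.
It follows that each misses the other.
By Lemma~\ref{WHOLE}, clashing translates of $a$ and $b$ have the same $B$-edge.
Their caps intersect, so they are inside the same translate of $\sigma$, and they have its stabilizer.
By (U), there is at most one orbit of such pairs.
After replacing $b$ by a translate, $(a,b)$ is tame.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{MERGE}]
Apply parts (b) and (c) of Lemma~\ref{MOVES} with $A$ and $B$ exchanged.
This gives a path of $A$-unicorns in $D(u)$ that starts at $u$ and ends within distance $1$ of $A$.
Let $\alpha$ be a term of this path with $|\alpha|=3$.
By Lemma~\ref{MOVES}(d), $D(\alpha)$ has a leaf $\beta$ which is an $A_1$-square, and $|\beta|\leq4$.
As $A$ and $A_1$ are compatible, there are no clashes.
So $(\alpha,\beta)$ is a tame pair at stage $1$.

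Lemma~\ref{STEP} now gives a tame pair at stage $L$.
By Lemma~\ref{CLOSE}(b), some $C$-unicorn lies within distance $3$ of $u$, and hence within distance $4$ of $W$.
\end{proof}

\section{Hyperbolicity and Quasiconvexity}

The remaining arguments are metric, and use only Propositions~\ref{PATHS} and~\ref{MERGE}.

\begin{lem}\label{ROOT}
Let $P$ be a path of length $\ell\geq1$ from $A$ to $B$.
Then $\cL(A,B)$ lies within $25\sqrt\ell$ of $P$.
Every vertex of a geodesic $[A,B]$ lies within $51\sqrt{d(A,B)}$ of $\cL(A,B)$, and hence within $76\sqrt\ell$ of $P$.
\end{lem}

\begin{proof}
Let $W\in\cL(A,B)$ and $D=d(W,P)$.
We may assume that $D\geq21$.
Put $m=\lfloor D/21\rfloor\geq D/42$ and $k=\lceil\ell/m\rceil$.
Choose vertices $A=C_0,\ldots,C_k=B$ of $P$ with $d(C_i,C_{i+1})\leq m$.

Suppose that $8k\leq D$.
By induction we find $W_i\in\cL(C_i,B)$ with $d(W,W_i)\leq4i$.
Indeed, $d(W_i,C_i)\geq D/2>10m$, so Proposition~\ref{MERGE} produces $W_{i+1}$.
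But $W_k=B$, so $d(W,B)\leq D/2$, which is absurd.
Hence $D<8k\leq8+336\ell/D$, and this gives $D\leq25\sqrt\ell$.

For the second statement we may assume $A\neq B$.
Put $E=25\sqrt{d(A,B)}$, and let $x$ be a vertex of $[A,B]$.
Follow a path from $A$ to $B$ in $\cL(A,B)$, and choose a nearest point of $[A,B]$ for each of its vertices.
Some two consecutive choices have $x$ between them, and they are at most $2E+1$ apart.
So $x$ is within $2E+1$ of $\cL(A,B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
We follow the usual proof of the Morse lemma.
Let $q$ be a path in which each subpath has length at most three times the distance between its ends.
Let $\lambda$ be a geodesic with the same ends, and let $x$ be a vertex of $\lambda$ at maximal distance $D$ from $q$.

Take $y$ and $z$ on $\lambda$ at distance $2D$ from $x$ on either side, or at the end of $\lambda$ if that comes first.
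Let $y'$ and $z'$ be nearest points of $q$, so that $d(y',z')\leq6D$.
Travel from $y$ to $y'$, along $q$ to $z'$, and then to $z$.
This path has length at most $20D$ and stays at distance at least $D$ from $x$.
Lemma~\ref{ROOT} gives $D\leq76\sqrt{20D}$, so $D<1.2\cdot10^5$.

Conversely, choose a nearest point of $q$ for each vertex of $\lambda$.
Each vertex of $q$ lies between two consecutive choices, on a subpath of length at most $3(2D+1)$.
So $q$ lies within $4D+3<10^6$ of $\lambda$.

Now take a geodesic triangle with corners $A$, $B$ and $C$.
Let $p$ be a vertex of $[A,B]$ nearest to $C$.
For $s\in[C,p]$ and $t\in[A,B]$, we have $d(s,p)\leq d(s,t)$, and so $d(s,p)+d(p,t)\leq3d(s,t)$.
The argument above therefore applies to $[C,p]\cup[p,A]$ and to $[C,p]\cup[p,B]$.
Hence $[A,B]$ lies within $10^6$ of $[C,A]\cup[C,B]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CONVEX}]
Let $\cS'$ be one of the listed sets.
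We first show that $\cL(A,B)\subset\cS'$ for $A,B\in\cS'$.
Recall that $\cL(A,B)$ depends only on $A$ and $B$, and that Sections~\ref{PRELIM}--\ref{SURGERY} do not use the non-ascending hypothesis.

In case (1), apply Lemma~\ref{SPLIT} to $\cS(\cA',\cH')$.
In case (2), let $\cA^+$ be the closure under pairwise intersection of $\cA$ together with the edge stabilizers of $T$.
These stabilizers are elliptic in $A$ and $B$, by compatibility.
So $A$, $B$ and $T$ are vertices of $\cS(\cA^+,\cH\cup\cA^+)$, and Lemma~\ref{MOVES}(e) applies.

Take a geodesic with ends in $\cS'$, and a vertex $x$ on it at maximal distance $D$ from $\cS'$.
Choose $y$ and $z$ as in the previous proof, with nearest points $y',z'\in\cS'$.
By Lemma~\ref{ROOT}, a geodesic $[y',z']$ lies within $51\sqrt{6D}$ of $\cS'$.
So the path $[y,y']\cup[y',z']\cup[z',z]$ stays at distance at least $D-51\sqrt{6D}$ from $x$.
Its length is at most $8D$.
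Hence $D-51\sqrt{6D}\leq76\sqrt{8D}$, and $D<2\cdot10^5$.

The last assertion follows from \cite[Proposition~2.6]{KR}.
That result starts with a $\delta$-hyperbolic graph and any family of $c$-quasiconvex subgraphs, and adds an edge between any two vertices in a common member.
It states that the new graph is hyperbolic, with a constant depending only on $\delta$ and $c$.
\end{proof}

\section{The Hypothesis Cannot Be Dropped}\label{NECESSARY}

The trees used below are the familiar ones in the deformation space of a solvable Baumslag--Solitar group; compare~\cite{Clay,GL}.

\begin{exmp}
Let $G=BS(1,30)=N\rtimes\langle t\rangle$, where $N=\Z[1/30]$ and $t$ acts as multiplication by $30$.
Let $\cA=\cH$ consist of the subgroups $q\Z$, where $q=2^i3^j5^k$ with $i,j,k\in\Z$.
Their conjugacy classes are indexed by $\Lambda=\Z^3/\Z(1,1,1)$.
Join two points of $\Lambda$ if they differ by a vector with entries in $\{0,1\}$.
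This makes $\Lambda$ the triangular lattice in the plane.
We show that $\Lambda$ embeds isometrically in $\cS$, so that $\cS$ is not hyperbolic.

Let $T_q$ be the tree whose vertices are the cosets in $N$ of the groups $30^nq\Z$, for $n\in\Z$, with each coset joined to the next larger one containing it.
Then $T_q\in\cS$.
If $m$ divides $30$ and $1<m<30$, then using also the cosets of the groups $30^nmq\Z$ gives a common refinement of $T_q$ and $T_{mq}$.
So $q\mapsto T_q$ defines a $1$-Lipschitz map $\Lambda\to\cS$.
Sending a splitting to the conjugacy class of its edge stabilizers gives a left inverse.
It remains to show that this is $1$-Lipschitz too.

Two adjacent vertices of $\cS$ have a common refinement $T$ given by Lemma~\ref{WALLS}.
It is minimal, it has two orbits of edges, and all members of $\cA$ are elliptic in it.
The normal subgroup $N$ fixes no vertex, since otherwise it would fix every edge.
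Being an increasing union of elliptic subgroups, $N$ fixes a unique end, and $G$ fixes this end as well.

Orient the edges toward that end.
Each vertex has one outgoing edge and at least one incoming edge, so $G\backslash T$ is a circle of length two.
Thus the two orbits alternate along a ray to the end, and $t$ shifts the height function by two.
Stabilizers increase along the ray.
So three consecutive edges have stabilizers
\[
30q\Z\subset q'\Z\subset q\Z ,
\]
and the classes of $q$ and $q'$ are equal or adjacent in $\Lambda$.
\end{exmp}

\begin{thebibliography}{99}

\bibitem{Aougab} T.~Aougab, \emph{Uniform hyperbolicity of the graphs of curves}, Geom. Topol. \textbf{17} (2013).

\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{Hyperbolicity of the complex of free factors}, Adv. Math. \textbf{256} (2014).

\bibitem{Bowditch} B.~H. Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. \textbf{269} (2014).

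\bibitem{Clay} M.~Clay, \emph{Deformation spaces of $G$-trees and automorphisms of Baumslag--Solitar groups}, Groups Geom. Dyn. \textbf{3} (2009).

\bibitem{CQR} M.~Clay, Y.~Qing and K.~Rafi, \emph{Uniform fellow traveling between surgery paths in the sphere graph}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem{CRS} M.~Clay, K.~Rafi and S.~Schleimer, \emph{Uniform hyperbolicity of the curve graph via surgery sequences}, Algebr. Geom. Topol. \textbf{14} (2014).

\bibitem{Dunwoody} M.~J. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. (3) \textbf{38} (1979).

\bibitem{Forester} M.~Forester, \emph{Deformation and rigidity of simplicial group actions on trees}, Geom. Topol. \textbf{6} (2002).

\bibitem{Guirardel} V.~Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005).

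\bibitem{GL} V.~Guirardel and G.~Levitt, \emph{Deformation spaces of trees}, Groups Geom. Dyn. \textbf{1} (2007).

\bibitem{HM} M.~Handel and L.~Mosher, \emph{The free splitting complex of a free group, I: hyperbolicity}, Geom. Topol. \textbf{17} (2013).

\bibitem{HMrel} M.~Handel and L.~Mosher, \emph{Relative free splitting and free factor complexes I: Hyperbolicity}, arXiv:1407.3508; see also the overview, arXiv:2607.19249.

\bibitem{Hatcher} A.~Hatcher, \emph{Homological stability for automorphism groups of free groups}, Comment. Math. Helv. \textbf{70} (1995).

\bibitem{HPW} S.~Hensel, P.~Przytycki and R.~C.~H. Webb, \emph{1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem{HH} A.~Hilion and C.~Horbez, \emph{The hyperbolicity of the sphere complex via surgery paths}, J. Reine Angew. Math. \textbf{730} (2017).

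\bibitem{Horbez} C.~Horbez, \emph{Hyperbolic graphs for free products, and the Gromov boundary of the graph of cyclic splittings}, J. Topol. \textbf{9} (2016).

\bibitem{KR} I.~Kapovich and K.~Rafi, \emph{On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. \textbf{8} (2014).

\bibitem{Lassonde} R.~M. Lassonde, \emph{Splittings of non-finitely generated groups}, arXiv:1105.5478.

\bibitem{Mann} B.~Mann, \emph{Hyperbolicity of the cyclic splitting complex}, arXiv:1212.2986.

\bibitem{MM} H.~A. Masur and Y.~N. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem{NSSS} G.~Niblo, M.~Sageev, P.~Scott and G.~A. Swarup, \emph{Minimal cubings}, Internat. J. Algebra Comput. \textbf{15} (2005).

\bibitem{Scott} P.~Scott, \emph{The symmetry of intersection numbers in group theory}, Geom. Topol. \textbf{2} (1998).

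\bibitem{SS} P.~Scott and G.~A. Swarup, \emph{Splittings of groups and intersection numbers}, Geom. Topol. \textbf{4} (2000).

\end{thebibliography}

\end{document}
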